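\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,theorem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\g}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{Stable and generic breakdown for the Muskat problem\\ after turning}
\author{Claude}
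\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Muskat interface which starts as a stable graph can turn over, and there are special examples in which it later loses smoothness. We prove that breakdown is the typical outcome for data taken shortly before any transversal turning. There is an open set of real-analytic stable graphs whose curvature blows up in finite time at a prescribed rate. There is an open set in $H^4$ in which every nowhere analytic datum turns over and then admits no continuation, even as a $C^{1,\nu}$ curve. In both cases we identify the lifespan. The proofs rest on an exact reformulation of the Muskat equation as a nonsingular ordinary differential equation for two curves, one on each side of the interface.
\end{abstract}

\section{Introduction}

In the Muskat problem two incompressible fluids move through a porous medium according to Darcy's law,
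$$u=-\nabla\mathsf p-(0,\rho),\qquad \nabla\cdot u=0,\qquad \rho_t+u\cdot\nabla\rho=0.$$
We take equal viscosities and no surface tension. The density is $\rho^1$ above a periodic interface and $\rho^2=\rho^1+2$ below it.

We identify $\R^2$ with $\C$. A \emph{curve} is an injective $C^1$ map $z:\R\to\C$ with $z'\ne0$ and $z(\al+2\pi)=z(\al)+2\pi$, or its image. We call the two components of its complement \emph{above} and \emph{below}, whether or not it is a graph. With $K(w)=\frac12\cot\frac w2$ and $\T=\R/2\pi\Z$, the interface $\Gamma_t$ obeys
\begin{equation}\label{muskat}
z_t(\al)=\frac1\pi\int_\T \re K(z(\al)-z(\be))\,(z'(\al)-z'(\be))\,d\be+c(\al,t)z'(\al),
\end{equation}
where the real function $c$ only affects the parametrization \cite{DY,CCFGL}. A \emph{solution of class $C^{1,\nu}$}, $0<\nu<1$, is a family of curves satisfying \eqref{muskat} in a parametrization which is $C^1$ in $(\al,t)$ and bounded in $C^{1,\nu}$ as a function of $\al$. A solution is \emph{analytic} if, locally in time, it has a parametrization which extends to a fixed complex strip, holomorphic in $\al$ and $C^1$ in $(\al,t)$. The Rayleigh-Taylor function is
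$$\sigma=\frac{\re z'}{|z'|^2}.$$
The stable regime $\sigma>0$ consists of the graphs.

In that regime the problem is parabolic. It is locally well posed even in critical spaces \cite{AN,CNX}, and globally well posed for slopes less than one \cite{Cam}. Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{CCFGL} proved that for an open set of stable data in $H^4$ the interface turns over, so that $\sigma$ becomes negative. The solution survives the turning because it has become analytic.

Much less is known about what follows. Castro, C\'ordoba, Fefferman and Gancedo \cite{CCFG} constructed a solution which turns and later belongs to $C^3$ but not to $C^4$. They prescribe the singular curve and solve backwards in time, which does not tell whether nearby data break down. C\'ordoba, G\'omez-Serrano and Zlato\v s \cite{CGZ} found solutions which turn and then become graphs again. Shi \cite{Shi1,Shi2} proved that $H^6$ solutions are analytic where $\sigma\ne0$, and studied how analyticity degenerates at the turnover points. Turned interfaces can also be continued as weak solutions with a mixing zone \cite{CFM}. Singularities of other kinds are known for an interface touching a wall \cite{Z} and for smooth densities \cite{Zheng}.

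The question we address is whether breakdown after turning is exceptional or typical. We say that an analytic solution \emph{turns transversally} at time $t_*$ if $\sigma(\cdot,t_*)\ge0$, this function has a zero, and $\pa_t\sigma<0$ at each of its zeros. We use two results of \cite{CCFGL}.
\begin{itemize}
\item[(A)] Every real-analytic curve is the value at $t=0$ of an analytic solution defined for small $|t|$ (Theorem 5.1 there).
\item[(B)] There is an analytic solution which turns transversally (Lemma 5.3 and Theorem 5.4 there).
\end{itemize}

Fix $0<\g<1$. For $\om>0$ let $E_\om$ be the Banach space of $2\pi$-periodic functions $f$ which are holomorphic in $|\im x|<\om$, continuous on the closed strip, real on $\R$, and such that
$$\|f\|_{E_\om}=\|f(\cdot+i\om)\|_{C^{1,\g}(\T)}<\infty.$$
We let $E_0$ be the real space $C^{1,\g}(\T)$. Our main results are the following.

\begin{thm}\label{main1}
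Take any analytic solution which turns transversally. Let $\delta>0$ be small, and let the graph of $f^0$ be its interface a time $\delta$ before the turning. If $\om\ge0$ is small enough, depending on $\delta$, then $f^0$ has an open neighborhood $\cU$ in $E_\om$ with these properties.
\begin{itemize}
\item[(a)] For every $f\in\cU$ there are a time $T=T(f)\in(\delta,3\delta)$ and a solution $\Gamma_t$, analytic for $0<t<T$, which converges in $C^1$ to the graph of $f$ as $t\to0$. It is the only such solution. Its $C^{1,\g}$ norm and arc-chord constant stay bounded, and it converges in $C^1$ to a curve $\Gamma_T$ as $t\to T$. For $t$ near $T$ we have $\sigma<0$ on an arc.
\item[(b)] For every $f$ in an open and dense subset of $\cU$, the curvature $\kappa$ satisfies
$$c\,(T-t)^{\g-1}\le\|\kappa(\cdot,t)\|_{L^\infty}\le C\,(T-t)^{\g-1}\qquad\text{as }t\to T,$$
with $c,C>0$ depending on $f$. The curve $\Gamma_T$ is not $C^{1,\g'}$ for any $\g'>\g$. No solution of class $C^{1,\nu}$, for any $\nu>0$, starts from $\Gamma_T$.
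\end{itemize}
\end{thm}

With $\om>0$ this is curvature blow-up for an open set of real-analytic stable data. With $\om=0$ the set $\cU$ also contains open subsets of $H^4$ and of $C^\infty$, and for these we have:

\begin{thm}\label{main2}
Let $\om=0$ and $f\in\cU$. If a solution of class $C^{1,\nu}$ on some interval $[T,T']$, $T'>T$, starts from $\Gamma_T$, then $f$ is real-analytic on some interval. Consequently the lifespan is finite, and equal to $T(f)$,
\begin{itemize}
\item[(a)] for a residual subset of $\cU\cap H^4$, and for a residual subset of $\cU\cap C^\infty$;
\item[(b)] for an open and dense subset of $\cU\cap C^{k,\g}$, for every $k\ge1$.
\end{itemize}
\end{thm}

The time $T$ is described by the main tool of the paper. We attach to the interface two curves, $p$ in the upper fluid and $q$ in the lower one, which are Schwarz reflections of each other. We let them move by
$$\pa_tp=u(q)+i,\qquad \pa_tq=u(p)-i,$$
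so each point follows the fluid velocity at its partner, plus a vertical drift. This motion preserves the reflection, and the velocities can be computed from $p$ and $q$ alone. The resulting system \eqref{ode} has no singular integrals and loses no derivatives, whatever the sign of $\sigma$. The curves separate while $\sigma>0$ and approach each other while $\sigma<0$. The time $T$ is the first positive time at which they touch.

We proceed as follows. Section 2 derives the system and shows that it is equivalent to \eqref{muskat}. Section 3 gives estimates which remain valid as the curves touch. They come from an almost conserved quantity that measures roughness at each point and scale. In Section 4 we find a collision for the turning solution, and in Section 5 we follow all nearby data up to their collision. Section 6 proves the blow-up of curvature, and Section 7 rules out continuation.

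\begin{rem}
The open sets in Theorems \ref{main1}(b) and \ref{main2}(b) are open in H\"older norms. In $H^4$ and $C^\infty$ we obtain residual sets, and we do not know whether some open set there consists entirely of data with finite lifespan. The singularities occur where $\sigma<0$, so nothing is claimed about blow-up in the stable regime. As in \cite{CCFGL,CCFG}, uniqueness before time $T$ is understood among analytic solutions.
\end{rem}

\begin{rem}
Following complex singularities is a classical method in one-phase Hele-Shaw flow \cite{Ri,Ta} and for vortex sheets \cite{CO}. For two phases, the Schwarz function was used to find exact solutions in \cite{Ho,ASN}, and moving complex contours are central in \cite{CCFG,Shi1}. That regularity forces analyticity in an ill-posed regime is an idea of \cite{Le,Wu,Shi1}. We have not found the closed system \eqref{ode} in the literature.
\end{rem}

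\section{The contour equation and a pair of curves}

\subsection{A holomorphic vector field}

For a curve $\Gamma$ of class $C^{1,\nu}$ consider the integral over one period
\begin{equation}\label{U}
U(w)=\frac1{2\pi}\int_\Gamma K(w-z)\,d\bar z .
\end{equation}
Write $U_+$ for its restriction above $\Gamma$ and $U_-$ for its restriction below. By the Plemelj-Privalov theorem, $U_\pm$ are $C^\nu$ up to $\Gamma$, $|U_\pm'|\le C\dist(\cdot,\Gamma)^{\nu-1}$, and on $\Gamma$
\begin{equation}\label{plemelj}
U_\pm=U_{pv}\mp\frac i2\,\frac{\bar z'}{z'},
\end{equation}
where $U_{pv}$ is the principal value. The fluid velocities are $-\ov{U_\pm}\pm\frac i2$, although we shall not need this. We define
\begin{equation}\label{X}
X(z,\zeta)=(X_1,X_2)=\Big(\frac i2-\ov{U_-(\bar\zeta)},\ \frac i2-U_+(z)\Big).
\end{equation}
This vector field is holomorphic on the set of $(z,\zeta)\in\C^2$ with $z$ above $\Gamma$ and $\bar\zeta$ below $\Gamma$. It is divergence free.

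\begin{lemma}\label{char}
Equation \eqref{muskat} holds if and only if there is a complex function $v(\al,t)$ such that
\begin{equation}\label{tangent}
X(z,\bar z,t)=(z_t,\bar z_t)+v\,(z',\bar z').
\end{equation}
In that case $\im v=\sigma$.
\end{lemma}

Proof: We use $2\re K=K+\bar K$ and $PV\int_\Gamma K(z(\al)-z)\,dz=0$. The normal component of \eqref{muskat} is then
$$\bar z'z_t-z'\bar z_t=\frac1{2\pi}\int_\T(K+\bar K)\big(z'(\al)\bar z'(\be)-\bar z'(\al)z'(\be)\big)d\be=z'U_{pv}-\bar z'\,\ov{U_{pv}}.$$
By \eqref{plemelj}, $z'U_{pv}=z'U_++\frac i2\bar z'$ and $\bar z'\,\ov{U_{pv}}=\bar z'\,\ov{U_-}+\frac i2z'$. So the right side is $\bar z'X_1-z'X_2$, which is \eqref{tangent}. Subtracting the conjugate of the second component of \eqref{tangent} from the first gives
$$2i\,z'\im v=X_1-\bar X_2=i+\ov{U_+-U_-}=i+iz'/\bar z'=2i\,z'\sigma.$$
\qed

For an analytic solution put $z^*(\xi,t)=\ov{z(\bar\xi,t)}$. Moving the contour in \eqref{U}, we see that $U_\pm$ extend holomorphically across $\Gamma_t$, locally uniformly in $t$. So $v$ and \eqref{tangent} extend to a strip, and there
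\begin{equation}\label{flow}
\dot\xi=v(\xi,t)\quad\Longrightarrow\quad (z,z^*)(\xi(t),t)\ \text{is a trajectory of }X .
\end{equation}

\subsection{A closed system}

A \emph{pair} consists of two $C^{1,\g}$ curves $p,q$, with images $P,Q$, such that $Q$ lies strictly below $P$. For a pair we define
\begin{equation}\label{Upair}
\begin{split}
U_-(w)&=\frac1{2\pi}\int_\T K(w-p(\be))\,\bar q'(\be)\,d\be\qquad (w\text{ below }P),\\
U_+(w)&=\frac1{2\pi}\int_\T K(w-q(\be))\,\bar p'(\be)\,d\be\qquad (w\text{ above }Q),
\end{split}
\end{equation}
and we define $X$ by \eqref{X}. We write $Z=(p,\bar q)$ and $d=\dist(P,Q)$, and we consider the system $\pa_tZ=X(Z)$, that is,
\begin{equation}\label{ode}
\pa_tp=\frac i2-\ov{U_-(q)},\qquad \pa_t\bar q=\frac i2-U_+(p).
\end{equation}
The kernels are never evaluated at their poles. Hence \eqref{ode} is a locally Lipschitz ordinary differential equation both in $C^1$ and in $C^{1,\g}$. The $C^{1,\g}$ norm grows at most exponentially while the $C^1$ norm and $1/d$ are bounded. The system is invariant under $(p,q)\mapsto(\bar q,\bar p)$, which exchanges the roles of $U_+$ and $U_-$.

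Let $R$ be the open region between $P$ and $Q$. We call $(p,q)$ a \emph{mirror pair} if there is a function $S$, holomorphic in $R$ and continuous on its closure, such that
$$S(w+2\pi)=S(w)+2\pi,\qquad S(p(\al))=\bar q(\al),\qquad S(q(\al))=\bar p(\al).$$

\begin{lemma}\label{core}
For a mirror pair, the set $\Gamma=\{w\in R:S(w)=\bar w\}$ is an analytic curve separating $P$ from $Q$. We call it the \emph{core}. The functions \eqref{Upair} extend the functions $U_\pm$ defined by \eqref{U}. Moreover
\begin{equation}\label{Sprime}
S'=i(U_+-U_-)\ \text{ in }R,\qquad S'(p)=\bar q'/p',\qquad S'(q)=\bar p'/q'.
\end{equation}
\end{lemma}

Proof: By the argument principle on the annulus $R/2\pi\Z$, the map $w\mapsto\ov{S(w)}$ is an anticonformal bijection of $R$. Its square is holomorphic and is the identity on the boundary, so it is an involution. Map $R$ conformally onto a strip $|\im\xi|<\ell$, commuting with translation by $2\pi$. The involution becomes $\xi\mapsto\bar\xi+c$ with $c$ real, so $c=0$ and $\Gamma$ is the image of the real axis.

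In \eqref{U} write $d\bar z=dS$. Move the contour to $P$ if $w$ is below $\Gamma$, and to $Q$ if $w$ is above. After an integration by parts this needs only the continuity of $S$, and it gives \eqref{Upair}. The first formula in \eqref{Sprime} holds on $\Gamma$ by \eqref{plemelj}, hence in $R$. The functions \eqref{Upair} are H\"older up to $P$ and $Q$, so $S'$ is continuous up to the boundary and the other two formulas follow. \qed

By \eqref{Sprime} and the maximum principle, $|S'|\le\sup(|q'/p'|+|p'/q'|)$. The Arzel\`a-Ascoli theorem then shows that a pair which is a $C^1$ limit of mirror pairs is a mirror pair, and that the cores converge.

\begin{thm}\label{equiv}
Let a family of pairs solve \eqref{ode} on an interval $J$, and suppose that it is a mirror pair at one time. Then it is a mirror pair at all times, and the cores form an analytic solution of \eqref{muskat}. Any analytic solution on $J$ which equals the core at one time equals it at all times.
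\end{thm}

Proof: The set of times at which we have a mirror pair is closed. Let $t_0$ belong to it. Let $\hat\Gamma_t$ be any analytic solution which equals the core at $t_0$; there is one by (A). Denote its parametrization by $z$ and its vector field by $\hat X$.

Let $R'$ be the closed region between $P_{t_0}$ and the curve $z(\R-ir,t_0)$, with $r>0$ small. The field $\hat X$ is holomorphic near the graph of $S$ over $R'$. Transport this graph by the flow of $\hat X$, and let $(\hat p,\bar{\hat q})$ be the image of $(p,\bar q)(\cdot,t_0)$. For $t$ near $t_0$ the flow is holomorphic and $C^1$ close to the identity. So the image is the graph of a holomorphic function $S_t$, over a region which is bounded above by $\hat p$ and contains $\hat\Gamma_t$. By \eqref{flow}, $S_t(w)=\bar w$ on $\hat\Gamma_t$.

By the argument principle, $\ov{S_t}$ maps the region between $\hat\Gamma_t$ and $\hat p$ bijectively onto the region between $\hat q$ and $\hat\Gamma_t$. The conjugate of the inverse map extends $S_t$ holomorphically to the latter region. Thus $(\hat p,\hat q)$ is a mirror pair with core $\hat\Gamma_t$. By Lemma \ref{core} its vector field agrees with $\hat X$, so it solves \eqref{ode}. By uniqueness for \eqref{ode}, it equals $(p,q)$ near $t_0$. The theorem follows because $J$ is connected. \qed

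\section{Estimates up to the contact of the curves}

We call a curve $p$ \emph{$M$-regular} if, for all real $\al,\be$,
$$|p(\al)-\al|+|p'(\al)|\le M,\qquad |p(\al)-p(\be)|\ge\frac{|\al-\be|}M,$$
and $|p'(\al)-p'(\be)|\le\frac1{10M}$ when $|\al-\be|\le\frac1M$. A family of curves which is compact in $C^1$ has a $C^1$ neighborhood made of $M$-regular curves, for some $M$. In this section $p$ and $q$ are $M$-regular, constants may depend on $M$ and $\g$, and $h=|\al-\be|$.

There is $r_0>0$ such that for $0<r\le r_0$ the point $w=p(\al)-irp'(\al)$ lies below $P$ and
\begin{equation}\label{geom}
|w-p(\be)|\ge c\,(r+h).
\end{equation}
The same holds above $P$ for $p(\al)+irp'(\al)$. Conversely, let $w$ be any point below $P$ and let $p(\al)$ be a nearest point. Then $w$ has the above form with $r$ comparable to $\dist(w,P)$, and \eqref{geom} holds with no restriction on $r$.

\subsection{An almost conserved quantity}

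Put $H=[p']_{C^\g}+[q']_{C^\g}$ and
$$N=\sup_w\,\dist(w,P)^{1-\g}|U_-'(w)|+\sup_w\,\dist(w,Q)^{1-\g}|U_+'(w)|.$$
We introduce
$$W(\al,\be)=p'(\al)\bar q'(\be)-\bar q'(\al)p'(\be),\qquad \cW(\al,r)=\int_\R\frac{W(\al,\be)}{(\be-\al+ir)^2}\,d\be .$$
Then $|W|\le CHh^\g$ and $|\cW|\le CHr^{\g-1}$. Since $K'(w)=-\sum_n(w+2\pi n)^{-2}$ and $\int_\R(w-p)^{-2}p'\,d\be=0$, we have for every $\al$
\begin{equation}\label{Uprime}
U_-'(w)=-\frac1{2\pi p'(\al)}\int_\R\frac{W(\al,\be)}{(w-p(\be))^2}\,d\be .
\end{equation}
Estimates for $U_+$ always follow from those for $U_-$ by symmetry. From \eqref{geom} and \eqref{Uprime} we get $N\le CH$. Integrating the derivatives along paths gives the usual consequence
\begin{equation}\label{holder}
\|U_\pm\|_{C^\g}\le C(1+H)
\end{equation}
on the closed regions where these functions are defined.

Fix $\theta\in(0,1]$ such that $\g_1=\g(1+\theta)<1$. For $w=p(\al)-irp'(\al)$ we have
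$$p(\be)-w=p'(\al)(\be-\al+ir)+O\big(h\min(1,Hh^\g)\big).$$
So for $r\le r_0$,
\begin{equation}\label{kernel}
\left|\frac{p'(\al)^2}{(w-p(\be))^2}-\frac1{(\be-\al+ir)^2}\right|\le C\frac{(Hh^\g)^\theta}{(r+h)^2}.
\end{equation}
Together with \eqref{Uprime}, this gives
\begin{equation}\label{UW}
\big|2\pi p'(\al)^3\,U_-'(w)+\cW(\al,r)\big|\le CH^{1+\theta}r^{\g_1-1}.
\end{equation}

Differentiating \eqref{ode} in $\al$ we find
\begin{equation}\label{lin}
\pa_tp'=-b\,\bar q',\qquad\pa_t\bar q'=-a\,p',\qquad a=U_+'(p),\quad b=\ov{U_-'(q)}.
\end{equation}
Therefore
\begin{equation}\label{Wt}
\pa_tW=-(a(\be)-a(\al))\,p'(\al)p'(\be)+(b(\be)-b(\al))\,\bar q'(\al)\bar q'(\be).
\end{equation}

\begin{lemma}\label{conserved}
Let $M$-regular pairs solve \eqref{ode} on an interval $[t_1,t_2]$ of length $\ell$, and suppose that for some $\lambda>0$
\begin{equation}\label{gap}
d(t)\ge\lambda\min(t-t_1,\,t_2-t).
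\end{equation}
Let $\bar H,\bar N$ be the suprema of $H,N$. Then, with constants depending also on $\lambda$,
\begin{gather}
\int_{t_1}^{t_2}(|a|+|b|)\,dt\le C\bar N\ell^\g,\label{int1}\\
\int_{t_1}^{t_2}\big(|a(\al)-a(\be)|+|b(\al)-b(\be)|\big)dt\le C\bar N\min(h,\ell)^\g,\label{int2}\\
|\cW(\al,r,t)-\cW(\al,r,t_1)|\le C\bar N\bar H^\theta r^{\g_1-1}\qquad(r\le r_0).\label{cons}
\end{gather}
\end{lemma}

Proof: We have $|a|+|b|\le Nd^{\g-1}$ and, by Cauchy's estimates, $|a'|+|b'|\le CNd^{\g-2}$. By \eqref{gap},
\begin{equation}\label{dint}
\int_{t_1}^{t_2} d^{\g-1}dt\le C\ell^\g,\qquad\int_{t_1}^{t_2}\min(d^{\g-1},hd^{\g-2})\,dt\le Ch^\g .
\end{equation}
This proves \eqref{int1} and \eqref{int2}.

The function $U_+'$ is holomorphic and bounded on and above $P$, while $w=p(\al)-irp'(\al)$ is below $P$. By Cauchy's theorem,
$$\int_\R\frac{(a(\be)-a(\al))\,p'(\be)}{(w-p(\be))^2}\,d\be=0.$$
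In the same way, $\zeta\mapsto\ov{U_-'(\bar\zeta)}$ is holomorphic and bounded on and above the curve $\bar q$. So the corresponding integral with $b$, $\bar q$ and $\bar q(\al)-ir\bar q'(\al)$ also vanishes. Insert \eqref{Wt} in the definition of $\cW$, and use \eqref{kernel} for $p$ and for $\bar q$. Only the errors remain:
$$|\pa_t\cW|\le C\int_\R\frac{\big(|a(\be)-a(\al)|+|b(\be)-b(\al)|\big)(Hh^\g)^\theta}{(r+h)^2}\,d\be .$$
Integrating in time and using \eqref{int2} gives \eqref{cons}. \qed

The error in \eqref{cons} is of lower order than the natural size $r^{\g-1}$ of $\cW$. This yields an a priori bound with no smallness assumption.

\begin{lemma}\label{apriori}
Given $M$, $\lambda$ and $H_1$, there are $A$ and $\ell_0>0$ with the following property. If the hypotheses of Lemma \ref{conserved} hold, $H(t_1)\le H_1$ and $\ell\le\ell_0$, then on $[t_1,t_2]$
$$H(t)\le A,\qquad\|Z(t)-Z(t_1)\|_{C^1}\le C(1+A)\ell^\g .$$
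\end{lemma}

Proof: Condition \eqref{gap} passes to subintervals $[t_1,t]$, and $H$ is continuous. So it suffices to show that $\bar H\le2A$ implies $\bar H\le A$. Assume $\bar H\le2A$, so that $\bar N\le CA$. Apply Gronwall's inequality to $Z'(\al)-Z'(\be)$, using \eqref{lin}, \eqref{int1} and \eqref{int2}. If $A\ell^\g\le1$ we get
\begin{equation}\label{HN}
\bar H\le C(H_1+\bar N).
\end{equation}

Now we improve the bound on $\bar N$. Write a point below $P_t$ as $w=p(\al)-irp'(\al)$, with $p(\al)$ a nearest point. If $r\ge\sqrt\ell$, we use $|W(t)-W(t_1)|\le CA\ell^\g$, which follows from \eqref{Wt} and \eqref{int2}. Then \eqref{Uprime} gives
$$r^{1-\g}|U_-'(w)|\le CH_1+CA\ell^{\g/2}.$$
If $r<\sqrt\ell\le r_0$, then \eqref{UW} and \eqref{cons} give
$$r^{1-\g}|U_-'(w)|\le CH_1+CA^{1+\theta}\ell^{(\g_1-\g)/2}.$$
Thus $\bar N\le C(H_1+1)$ if $\ell$ is small in terms of $A$. By \eqref{HN}, $\bar H\le C_1(H_1+1)$ with $C_1$ independent of $A$. We take $A=C_1(H_1+1)$. The last estimate follows from \eqref{holder}, \eqref{lin} and \eqref{int1}. \qed

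\subsection{The gap and the core}

\begin{lemma}\label{speed}
Let $M$-regular mirror pairs with $H\le A$ solve \eqref{ode}. For almost every $t$ there is $\al$ such that $|p(\al)-q(\al)|\le Cd$ and
$$\left|d'(t)-\frac{\re(p'(\al)+q'(\al))}{|p'(\al)|}\right|\le C(1+A)\,d^\g .$$
\end{lemma}

Proof: The function $d$ is locally Lipschitz. Let it be differentiable at $t$, and let $|p(\al)-q(\be)|=d$. Then $p(\al)-q(\be)=id\,p'(\al)/|p'(\al)|$. The segment joining these points lies in the closure of $R$ and meets the core at some point $z$. Since $|S'|\le C$ and $\ov{S(z)}=z$, the points $q(\al)$ and $p(\be)$ are within $Cd$ of $z$. By \eqref{holder} and \eqref{Sprime},
$$\pa_tp(\al)-\pa_tq(\be)=i+\ov{U_+(p(\be))-U_-(q(\al))}=i+i\,\frac{q'(\al)}{\bar p'(\al)}+O\big((1+A)d^\g\big).$$
The component of this vector in the direction of $ip'(\al)$ is $d'(t)$. \qed

\begin{lemma}\label{coregeom}
Let $\Gamma$ be the core of an $M$-regular mirror pair with $H\le A$, parametrized with constant speed. Its length per period, the $C^\g$ norm of its tangent and its arc-chord constant are bounded in terms of $M$ and $A$, independently of $d$. Moreover $|\kappa|\le CA\,d^{\g-1}$.
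\end{lemma}

Proof: Let $\mathbf t$ be the unit tangent, so that $S'=\bar{\mathbf t}^2$ on $\Gamma$. By \eqref{Sprime}, $S$ is the difference of primitives of $iU_+$ and $iU_-$. By \eqref{holder} each primitive satisfies Taylor's formula with error $O(|z-z_0|^{1+\g})$ in its own domain. For $z,z_0\in\Gamma$ we deduce, with constants depending on $M$ and $A$,
$$|\mathbf t^2(z)-\mathbf t^2(z_0)|\le C|z-z_0|^\g,\qquad\big|\im\big(\bar{\mathbf t}(z_0)(z-z_0)\big)\big|\le C|z-z_0|^{1+\g}.$$
Hence, in a disc of fixed radius about any of its points, $\Gamma$ is a single graph with bounded $C^{1,\g}$ norm. Since $\Gamma$ lies in $|\im w|\le M$, the first assertion follows.

Let $z\in\Gamma$ and let $\zeta$ be a nearest point of $P\cup Q$. Then $\ov{S(\zeta)}$ lies on the other curve, within $C|z-\zeta|$ of $z$. So $|z-\zeta|\ge cd$, and $2|\kappa|=|S''(z)|\le CNd^{\g-1}$. \qed

\section{From an analytic turning solution to a collision}

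To a function $f\in E_\om$ we attach the initial curves
\begin{equation}\label{init}
p(\al)=x+if(x),\qquad\bar q(\al)=x-if(x),\qquad x=\al+i\om .
\end{equation}
For $\om=0$ both $p$ and $q$ parametrize the graph of $f$. For $\om>0$ they are the images of the lines $\im x=\pm\om$ under $x+if(x)$. If they form a pair, this map is univalent in the strip by the argument principle. They then form a mirror pair, with $S(x+if(x))=x-if(x)$, whose core is the graph of $f$.

\begin{prop}\label{base}
Let $f^0$ be as in Theorem \ref{main1}, with $\delta$ and then $\om$ small. Let $\Gamma_t^0$ be the turning solution, with time shifted so that $\Gamma^0_0$ is the graph of $f^0$. There are $T_0\in(\delta,3\delta)$ and analytic curves $p^0,q^0$, depending in a $C^1$ way on $t\in[0,T_0]$, with initial values \eqref{init}, such that:
\begin{itemize}
\item[(i)] For $0<t<T_0$, and also for $t=0$ if $\om>0$, they form a mirror pair with core $\Gamma^0_t$ and solve \eqref{ode}.
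\item[(ii)] The functions $U^0_\pm$ extend holomorphically to a uniform neighborhood of the closed region between them.
\item[(iii)] At time $T_0$ we have $p^0(\al)=q^0(\al)$ for some $\al$. There is $c_0>0$ such that, at that time, $|p^0(\al)-q^0(\al)|\le c_0$ implies $\re\pa_\al p^0\le-c_0$ and $\re\pa_\al q^0\le-c_0$.
\end{itemize}
\end{prop}

Proof: In this proof the turning takes place at $t=0$ and the initial time is $-\delta$. Let $z$ parametrize the solution. For small $|t|$, the map $z(\cdot,t)$ is univalent in a fixed strip, to which $U^0_\pm\circ z$ and $v$ extend.

At the zeros of $\sigma(\cdot,0)$ we have $\pa_\al\sigma=0$ and $\pa_t\sigma<0$. So these points have a neighborhood $V$ in the $(\al,t)$ plane in which $\sigma$ is strictly decreasing along every path with speed at most $\sup|v|$. In particular $\sigma>0$ everywhere for small $t<0$.

Write $x+if^0(x)=z(\xi_0(x),-\delta)$, where $\xi_0$ is holomorphic near $\R$ and increasing on $\R$. Solve
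$$\dot\xi=v(\xi,t),\qquad\xi(\al,-\delta)=\xi_0(\al+i\om),$$
for $-\delta\le t\le2\delta$. If $\delta$ and $\om$ are small, $\xi$ stays well inside the strip and $\re\pa_\al\xi>0$. Put $p^0=z(\xi,t)$ and $q^0=z(\bar\xi,t)$. These are curves, and (ii) holds. As long as $y=\im\xi$ is positive for all $\al$, they form a mirror pair with $S=z^*\circ z^{-1}$. They solve \eqref{ode} by \eqref{flow} and Lemma \ref{core}.

By Lemma \ref{char}, $\dot y=\sigma(\re\xi,t)+gy$ with $g$ bounded. Hence there is $G=O(\delta)$, with $G(-\delta)=0$, such that
\begin{equation}\label{echo}
e^{-G(t)}y(t)=y(-\delta)+\int_{-\delta}^te^{-G(s)}\sigma(\re\xi(s),s)\,ds .
\end{equation}
So $y>0$ for $-\delta<t\le0$. Choose $\al$ such that $\re\xi(\al,0)$ is a zero of $\sigma(\cdot,0)$. Along this trajectory $\sigma=-\mu s+o(\delta)$, with $\mu>0$ independent of $\delta$. At $t=2\delta$ the integral in \eqref{echo} equals $-\frac32\mu\delta^2+o(\delta^2)$. It follows that $y(2\delta)<0$ if $\delta$, and then $\om$, is small. Let $T_0\in(0,2\delta)$ be the first time after $-\delta$ at which $y$ has a zero.

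Suppose $y(\al,T_0)=0$. By \eqref{echo}, $\sigma$ is negative somewhere on this trajectory. For small $\delta$ the whole path $(\re\xi(s),s)$ therefore lies in $V$. So $\sigma$ decreases along it and is negative at time $T_0$. Since $y(\cdot,T_0)\ge0$, the number $\pa_\al\xi$ is real, and hence positive. Thus $\pa_\al p^0=\pa_\al q^0=z'\,\pa_\al\xi$ has negative real part. These are the only $\al$ with $p^0(\al)=q^0(\al)$, so (iii) follows by compactness. \qed

\section{Following all nearby data up to the collision}

We first record a maximum principle of the type used in \cite{CGSV}.

\begin{lemma}\label{stab}
Let $f,g\in C([0,\eta];C^1(\T))$ be graph solutions, analytic for $t>0$. Then $\|f-g\|_{L^\infty}(t)\le e^{Ct}\|f-g\|_{L^\infty}(0)$, where $C$ depends only on a common modulus of continuity of $f_x$ and $g_x$.
\end{lemma}

Proof: For graphs, after an integration by parts, \eqref{muskat} reads
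$$f_t(x)=\frac1\pi PV\!\int_\R F\Big(\frac{f(y)-f(x)}{y-x}\Big)\frac{dy}{y-x},\qquad F(u)=\frac{u-m}{1+u^2},\quad m=f_x(x).$$
At a maximum $x$ of $\phi=f-g$, the number $m$ is the same for both solutions. So
$$\phi_t(x)=\frac1\pi\int_\R\tilde F\,\frac{\phi(y)-\phi(x)}{(y-x)^2}\,dy,$$
where $\tilde F$ is the mean of $F'$ between the two difference quotients. Now $F'(u)=(1+m^2-(u-m)^2)/(1+u^2)^2$ is bounded, and it is positive for $|u-m|<1$. So the integrand is nonpositive for $|y-x|$ below a fixed length, and $\phi_t(x)\le C\|\phi\|_{L^\infty}$. Minima are treated in the same way. \qed

\begin{prop}\label{reach}
There is a neighborhood $\cU$ of $f^0$ in $E_\om$ such that for each $f\in\cU$ there are $T\in(\delta,3\delta)$ and curves $p,q$, continuous on $[0,T]$ in the $C^1$ norm, with initial values \eqref{init} and these properties.
\begin{itemize}
\item[(i)] For $0<t<T$ they form a mirror pair and solve \eqref{ode}.
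\item[(ii)] For some $M,A$ and $\lambda>0$ they are $M$-regular, $H\le A$, and $d(t)\ge\lambda\min(t,T-t)$.
\item[(iii)] There is $\al_*$ with $p(\al_*,T)=q(\al_*,T)$ and $\re p'(\al_*,T)<0$.
\end{itemize}
\end{prop}

Proof: \emph{Step 1: separating the curves when $\om=0$.} Let $\|f-f^0\|_{C^{1,\g}}\le1$, and let $f_n$ be the Fej\'er means of $f$. Choose $\om_n\to0$ so small that \eqref{init}, for $f_n$ and $\om_n$, gives a mirror pair, and $\|f_n(\cdot+i\om_n)-f_n\|_{C^{1,\g}}\le1/n$. These pairs have $H\le H_1$, $d\to0$ and $\re(p'+q')=2$. Fix $M$ and $\ep_0$ such that all pairs within $\ep_0$ of them in $C^1$ are $M$-regular and satisfy $\re(p'+q')\ge1$. Take $A$ from Lemma \ref{apriori} with $\lambda=1/(2M)$.

Solve \eqref{ode} from these pairs. They remain mirror pairs by Theorem \ref{equiv}. As long as $\|Z(t)-Z(0)\|_{C^1}\le\ep_0$ and $H\le2A$, we have $d(t)\le d(0)+C(1+A)t$. So if $t\le\eta_0$, with $\eta_0$ small and $n$ large, Lemma \ref{speed} gives $d'\ge\lambda$. Then \eqref{gap} holds, and Lemma \ref{apriori} improves both assumed bounds. The solutions therefore exist on $[0,\eta_0]$ with
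$$H\le A,\qquad d(t)\ge\lambda t,\qquad\|Z(t)-Z(0)\|_{C^1}\le Ct^\g .$$
The constants are independent of $n$ and $f$. A subsequence converges in $C([0,\eta_0];C^1)$. The limit has initial values \eqref{init}, obeys the same bounds, and is a mirror pair solving \eqref{ode} for $t>0$. Its core is within $Ct$ of the graph of $f$. By Lemma \ref{coregeom} the core converges to this graph in $C^1$ as $t\to0$. After decreasing $\eta_0$ we may assume that $\eta_0<\delta$ and that the cores are graphs, uniformly bounded in $C^{1,\g}$.

Now let $f\to f^0$. By Lemma \ref{stab} the cores converge to $\Gamma_t^0$. So any limit point of $Z$ in $C([0,\eta_0];C^1)$ has core $\Gamma^0_t$, and consists of trajectories of the vector field of $\Gamma_t^0$. This field is Lipschitz by Proposition \ref{base}(ii). Hence $Z\to Z^0=(p^0,\bar q^0)$ in $C([0,\eta_0];C^1)$.

\emph{Step 2: the intermediate times.} Put $t_0=\eta_0$ if $\om=0$, and $t_0=0$ if $\om>0$. In both cases $Z(t_0)$ is a mirror pair, is bounded in $C^{1,\g}$, and converges to $Z^0(t_0)$ in $C^1$ as $f\to f^0$. Fix a small $\eta>0$ and put $t_1=T_0-\eta$. On $[t_0,t_1]$ the curves $p^0,q^0$ are disjoint. So for $f$ near $f^0$ the solution of \eqref{ode} exists on this interval, and it converges to $Z^0$ in $C^1$ as $f\to f^0$.

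The coefficients $a,b$ in \eqref{lin} then converge in $C^1(\T)$, uniformly in time, to those of $Z^0$. By Proposition \ref{base}(ii) the latter are bounded in $C^1(\T)$ independently of $\eta$. Gronwall's inequality therefore gives a constant $H_1$, \emph{independent of $\eta$}, such that
\begin{equation}\label{t1}
H\le H_1\ \text{ on }[t_0,t_1],\qquad\|Z(t_1)-Z^0(T_0)\|_{C^1}+d(t_1)\le C\eta,
\end{equation}
once $f$ is close enough to $f^0$, depending on $\eta$.

\emph{Step 3: the collision.} By Proposition \ref{base}(iii) we can fix $M$ and $\ep_0$ such that every pair within $\ep_0$ of $Z^0(T_0)$ in $C^1$ is $M$-regular and satisfies
\begin{equation}\label{neg}
|p(\al)-q(\al)|\le c_0/2\quad\Longrightarrow\quad\re p'(\al)\le-c_0/2,\quad\re q'(\al)\le-c_0/2 .
\end{equation}
Put $\lambda=c_0/(2M)$, and take $A>H_1$ and $\ell_0$ from Lemma \ref{apriori}. By Lemma \ref{speed} and \eqref{neg} there is $d_0>0$ such that $d'\le-\lambda$ as long as
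\begin{equation}\label{boot}
\|Z-Z^0(T_0)\|_{C^1}<\ep_0,\qquad H<2A,\qquad 0<d<d_0 .
\end{equation}
None of these constants depends on $\eta$. For small $\eta$, \eqref{boot} holds at $t_1$. Let $[t_1,T)$ be the maximal interval on which the solution exists and satisfies \eqref{boot}.

Since $d'\le-\lambda$, we have $T-t_1\le C\eta/\lambda$, and $d(s)\ge\lambda(t-s)$ for $t_1\le s\le t<T$. If $\eta$ is small, Lemma \ref{apriori} and \eqref{t1} give $H\le A$ and $\|Z-Z^0(T_0)\|_{C^1}\le\ep_0/2$. So the interval can only end because $d\to0$. The velocity is bounded by \eqref{holder}, so $Z(t)$ converges uniformly as $t\to T$, and hence in $C^1$. Lemma \ref{speed} and \eqref{neg} give (iii), and (ii) follows by combining the three steps. Finally $|T-T_0|\le C\eta$, so $T\in(\delta,3\delta)$. \qed

Proof of Theorem \ref{main1}(a): Let $\Gamma_t$ be the core. It is an analytic solution by Theorem \ref{equiv}. Uniqueness follows from Lemma \ref{stab} for small times, and from Theorem \ref{equiv} afterwards. Lemma \ref{coregeom} gives the uniform bounds. The normal velocity is bounded by \eqref{tangent} and \eqref{holder}, so $\Gamma_t$ converges in $C^1$ to a curve $\Gamma_T$.

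Put $z_*=p(\al_*,T)$. The regions above $P_T$, $\Gamma_T$ and $Q_T$ are nested, and $z_*$ lies on $P_T$ and $Q_T$. So the three curves pass through $z_*$ with the same oriented tangent. By Proposition \ref{reach}(iii), $\sigma<0$ on $\Gamma_T$ near $z_*$. The same then holds on $\Gamma_t$ for $t$ near $T$. \qed

We keep the notation $\al_*,z_*$. By \eqref{holder} we can pass to the limit in Lemma \ref{core}. At time $T$ the functions \eqref{Upair} still extend the functions $U_\pm$ of $\Gamma_T$, and
\begin{equation}\label{atT}
\bar q'=i\,(U_+(p)-U_-(p))\,p'.
\end{equation}

\section{Blow-up of curvature}

For the initial curves \eqref{init} we have $W(\al,\be)=2i\,(f'(\al+i\om)-f'(\be+i\om))$. Hence
$$\cW(\al,r,0)=-2i\,\cD f(\al,r),\qquad\cD f(\al,r)=\int_\R\frac{f'(\be+i\om)}{(\be-\al+ir)^2}\,d\be,$$
and $|\cD f(\al,r)|\le C\|f\|_{E_\om}r^{\g-1}$. Given a large integer $\Lambda$, put $r_j=\Lambda^{-j}$ and $\al_{j,n}=2\pi n\Lambda^{1-j}$ for $j\ge1$, $n\in\Z$. Define
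$$\cR=\Big\{f\in E_\om:\ \inf_{j,n}\,r_j^{1-\g}\,|\cD f(\al_{j,n},r_j)|>0\Big\}.$$
The next lemma adapts the familiar device of saturating wavelet coefficients \cite{Ja}.

\begin{lemma}\label{rough}
If $\Lambda$ is large enough, depending on $\g$, then $\cR$ is open and dense in $E_\om$.
\end{lemma}

Proof: Openness follows from the bound on $\cD$. For density, let $\psi(x)=(x-i)^{-2}$ and
$$G=\sum_{j\ge1}G_j,\qquad G_j(x)=r_j^{1+\g}\sum_{n\in\Z}c_{j,n}\,\psi\Big(\frac{x-\al_{j,n}}{r_j}\Big),$$
where $|c_{j,n}|=1$ and $c_{j,n}$ has period $\Lambda^{j-1}$ in $n$. For real $x$, $y\ge0$ and $k=0,1,2$,
$$|G_j^{(k)}(x-iy)|\le Cr_j^{1+\g-k}(1+y/r_j)^{-1-k}.$$
So $G$ is periodic, holomorphic in the lower half-plane, and $C^{1,\g}$ up to the boundary. Since $\psi''(-i)=3/8$, the same estimate for the other levels and the decay of $\psi''$ give
$$r_j^{1-\g}G''(\al_{j,n}-ir_j)=\tfrac38c_{j,n}+O(\Lambda^{\g-1}).$$
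Fix $\Lambda$ so that the error is at most $1/8$. The function $g(x)=G(x-i\om)+\ov{G(\bar x-i\om)}$ belongs to $E_\om$. By residues, $\cD g(\al,r)=-2\pi i\,G''(\al-ir)$.

Given $f$, choose $c_{j,n}$ so that $-ic_{j,n}$ has the same argument as $\cD f(\al_{j,n},r_j)$, and take $c_{j,n}=1$ if that number is zero. Then $r_j^{1-\g}|\cD(f+\ep g)(\al_{j,n},r_j)|\ge\pi\ep/2$. So $f+\ep g\in\cR$ for every $\ep>0$. \qed

We now let $f\in\cU\cap\cR$ and prove the assertions of Theorem \ref{main1}(b) on the curvature and on the regularity of $\Gamma_T$. Constants may depend on $f$. The upper bound follows from Lemma \ref{coregeom} and Proposition \ref{reach}(ii).

By Proposition \ref{reach}(ii), Lemma \ref{conserved} applies on every compact subinterval of $(0,T)$ with the same constants. By continuity,
\begin{equation}\label{consglobal}
|\cW(\al,r,t)+2i\,\cD f(\al,r)|\le Cr^{\g_1-1}\qquad(0\le t\le T,\ r\le r_0).
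\end{equation}
Let $j$ be large and $r=r_j$. Let $\al=\al_{j,n}$ be nearest to $\al_*$, so that $|\al-\al_*|\le\pi\Lambda r$. For a large constant $L$ and $T-r/L\le t\le T$, put $w=p(\al,t)-irp'(\al,t)$. Then, as $j\to\infty$,
$$w=z_*+(\al-\al_*-ir)\,p'(\al_*,T)+O(r/L)+o(r).$$
The curve $Q_T$ is tangent to $p'(\al_*,T)$ at $z_*$, and it has moved by $O(r/L)$ since time $t$. If $L$ is large, $w$ therefore lies below $Q_t$ at distance at least $cr$. The same is then true with $\Gamma_t$ in place of $Q_t$. By \eqref{UW}, \eqref{consglobal} and $f\in\cR$,
\begin{equation}\label{lower}
|U_-'(w,t)|\ge cr^{\g-1}-Cr^{\g_1-1}\ge c'r^{\g-1}.
\end{equation}

On the other hand, let $z_0$ be a point of $\Gamma_t$ nearest to $w$, and let $s$ be the arc length from $z_0$. Integrating over the whole curve,
$$U_-'(w,t)=-\frac1{2\pi}\int_{\Gamma_t}\frac{\bar{\mathbf t}^2(z)-\bar{\mathbf t}^2(z_0)}{(w-z)^2}\,dz .$$
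For $t<T$ let $k=\|\kappa(\cdot,t)\|_{L^\infty}$. By Lemma \ref{coregeom}, $|w-z|\ge c(r+s)$, and the numerator is at most $C\min(ks,s^\g)\le Ck^{1/2}s^{(1+\g)/2}$. Hence $|U_-'(w,t)|\le Ck^{1/2}r^{(\g-1)/2}$. Comparing with \eqref{lower}, we get $k\ge cr^{\g-1}$. Given $t$ near $T$, we take the largest $j$ with $r_j\ge L(T-t)$ and obtain
$$\|\kappa(\cdot,t)\|_{L^\infty}\ge c\,(T-t)^{\g-1}.$$

Finally take $t=T$ in \eqref{lower}. If $\Gamma_T$ were $C^{1,\g'}$ with $\g<\g'<1$, we would have $|U_-'(w,T)|\le Cr^{\g'-1}$, which is false for large $j$. We also see that
\begin{equation}\label{noext}
U_-(\cdot,T)\ \text{ has no holomorphic extension to a neighborhood of }z_* .
\end{equation}

\section{Breakdown without continuation}

The following lemma is a low regularity version of Shi's analyticity theorem \cite{Shi1}.

\begin{lemma}\label{analytic}
Let $\Gamma_t$, $T\le t\le T'$, be a solution of class $C^{1,\nu}$, and let $\sigma<0$ at $z_*\in\Gamma_T$. Then $U_+(\cdot,T)$ and $U_-(\cdot,T)$ extend holomorphically to a neighborhood of $z_*$.
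\end{lemma}

Proof: Let $z_*=z(\al_0,T)$ and $n=iz'/|z'|$ at that point. Near $(z_*,T)$ let $y(w,t)$ be the signed height of $w$ over $\Gamma_t$ in the direction $n$. It is a $C^1$ function. For small $\ep>0$ put
$$X^\ep(z,\zeta,t)=X(z+\ep n,\zeta-\ep\bar n,t).$$
Near $(z_*,\bar z_*,T)$, this field is holomorphic in a neighborhood of the set where $y(z,t)\ge0\ge y(\bar\zeta,t)$. On that set $X^\ep=X+O(\ep^\nu)$.

By \eqref{tangent}, at $(z_*,\bar z_*,T)$ the derivatives of $y(z,t)$ and of $-y(\bar\zeta,t)$ along $\pa_t+X$ both equal $\sigma|z'|<0$. By continuity, their derivatives along $\pa_t+X^\ep$ are at most $-c$ nearby. So the trajectory of $X^\ep$ which passes through $(z(\al,s),\bar z(\al,s))$ at time $s$ can be followed backwards to time $T$, and it satisfies
$$y(z(t),t)\ge c(s-t),\qquad-y(\bar\zeta(t),t)\ge c(s-t).$$
Let $Y(\al,s)$ be its position at time $T$. We work on the rectangle $|\al-\al_0|\le\tau_1$, $T\le s\le T+\tau_2$, where $\tau_2\ll\tau_1\ll1$ are independent of $\ep$.

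The map $Y$ is $C^1$. If $\Phi$ denotes the differential of the flow, then
$$Y_\al=\Phi\,(z',\bar z'),\qquad Y_s=\Phi\,\big((z_t,\bar z_t)-X^\ep\big).$$
Along the trajectory $|DX^\ep|\le C(s-t)^{\nu-1}$, so $|\Phi|\le C$. Since $X^\ep$ is divergence free, $\det\Phi=1$. By \eqref{tangent} we conclude that $\det(Y_\al,Y_s)=O(\ep^\nu)$.

Fix $w$ below $\Gamma_T$. The first component of $Y$ is on or above $\Gamma_T$, so we may apply Stokes' theorem to the pullback by $Y$ of $K(w-z)\,d\zeta$. The area integral is $O(\ep^\nu)$. The side $s=T$ gives the part of the integral \eqref{U} over the arc $|\al-\al_0|\le\tau_1$. The images of the other three sides have bounded length, and their first components stay a fixed distance away from $z_*+2\pi\Z$. So does the rest of $\Gamma_T$. Therefore, for $w$ near $z_*$,
$$U_-(w,T)=F_\ep(w)+o(1)\qquad\text{as }\ep\to0,$$
where the $F_\ep$ are holomorphic and uniformly bounded in a fixed disc about $z_*$. Montel's theorem gives the extension of $U_-$. The symmetry $z\mapsto\bar z$ of \eqref{muskat} gives that of $U_+$. \qed

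Lemma \ref{analytic} and \eqref{noext} show that for $f\in\cU\cap\cR$ no solution of class $C^{1,\nu}$ starts from $\Gamma_T$. With Lemma \ref{rough}, this completes the proof of Theorem \ref{main1}.

\medskip
Proof of Theorem \ref{main2}: Suppose that a continuation exists. By Lemma \ref{analytic}, $U_\pm(\cdot,T)$ extend holomorphically near $z_*$. These extensions agree with \eqref{Upair} by the identity theorem. By \eqref{atT} there is a function $S_*$, holomorphic near $z_*$, with $\bar q(\al,T)=S_*(p(\al,T))$ for $\al$ near $\al_*$. We shall carry the graph of $S_*$ back to time zero.

Let $w$ be close to $z_*$ and strictly above $P_T$. Using a nearest point, write $w=p(\al,T)+irp'(\al,T)$ with $r>0$. Let $Y(t)$ be the trajectory of the field $X$ of the pair with $Y(T)=(w,S_*(w))$, and put
$$e(t)=Y(t)-Z(\al,t)-irZ'(\al,t).$$
Then $e(T)=O(r^2)$. Suppose $|e(t)|\le c_1r$, with $c_1$ small. By \eqref{geom}, every point $(z,\zeta)$ of the segment from $Z(\al,t)$ to $Y(t)$ has $z$ on or above $P_t$ and $\bar\zeta$ on or below $Q_t$. At such points $|DX|\le Cd^{\g-1}$ and $|D^2X|\le Cd^{\g-2}$. Since $\pa_tZ'=DX(Z)Z'$, we obtain
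$$|\dot e|\le Cd^{\g-1}|e|+Cr\min(d^{\g-1},rd^{\g-2}).$$
By Proposition \ref{reach}(ii), the bounds \eqref{dint} hold on $[0,T]$. Gronwall's inequality gives $|e|\le Cr^{1+\g}$, which is less than $c_1r$ for small $r$. So $Y$ exists on all of $[0,T]$ and stays at distance at least $cr$ from the boundary of the domain of $X$.

It follows that $Y(0)=(Y_1,Y_2)$ is a holomorphic function of $w$, in a one-sided neighborhood of $z_*$ above $P_T$. It is continuous up to $P_T$, and its value at $p(\al,T)$ is $Z(\al,0)$. Thus the holomorphic functions
$$\phi_1=\frac{Y_1+Y_2}2,\qquad\phi_2=\frac{Y_1-Y_2}{2i}$$
have the real boundary values $\al$ and $f(\al)$. Map a one-sided Jordan neighborhood conformally onto a half-disc, with the arc of $P_T$ going to the diameter. By Schwarz reflection, $\phi_1$ and $\phi_2$ become real-analytic on the diameter. Since $\phi_1$ is not constant, $f=\phi_2\circ\phi_1^{-1}$ is real-analytic on some interval.

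It remains to describe the size of the set of nowhere analytic functions. Fix a disc with rational real center and rational radius, and an integer $m$. The functions in $H^4$, or in $C^\infty$, which extend holomorphically to that disc with modulus at most $m$ form a closed set with empty interior. Taking the countable union of these sets proves (a).

For (b), consider the set of $f\in C^{k,\g}$ with $f^{(k-1)}\in\cR$. It is open and dense by Lemma \ref{rough}, because $\cD$ vanishes on constants. Its elements are nowhere analytic. Indeed, if $f$ were analytic near a point, then $\cD f^{(k-1)}(\al,r)$ would be $O(\log(1/r))$ for $\al$ near that point. \qed

\end{document}
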